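\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\usepackage[shortlabels]{enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{re}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\vv}{\mathbf v}
\newcommand{\Sol}{\mathbf S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\Hac}{\mathcal H_{\rm ac}}
\newcommand{\wac}{w_{\rm ac}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
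\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks[2]

\begin{document}
\title[Soliton resolution for the Calogero--Moser lattice]
{Soliton resolution and stability of solitary waves for the Calogero--Moser lattice in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish soliton resolution for the infinite Calogero--Moser lattice
with arbitrary initial data of finite energy. In the energy norm, every
solution splits into at most countably many supersonic solitary waves and
a linear wave with an explicit phase correction. The correction can be
dropped for summable data, but not in general. We also show that the
solitary waves of Ingimarson and Pego are the only nontrivial traveling
waves of finite energy, and that they are orbitally and asymptotically
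stable at every speed. Both questions were left open by these authors.

The spectral analysis rests on a local trace formula for the infinite Lax
matrix, which gives simplicity, absolute continuity and the energy of each
eigenvalue without Jost solutions. The radiation is obtained from a
comparison principle for two solutions whose initial data agree on a
half-line.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
This work concerns the long-time behavior of the Calogero--Moser (CM)
lattice
\begin{equation}\label{eq:CM}
 \ddot x_j=\sum_{k\ne j}\frac{2}{(x_j-x_k)^3},\qquad j\in\Z,
\end{equation}
where the positions $x_j(t)\in\R$ increase with $j$. Each particle repels
all the others, and the configurations $x_j=j+\mathrm{const}$ are
equilibria. Linear waves on this background have group velocities in
$[-\pi,\pi]$. Power-law forces with a nearby exponent have been measured in
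chains of repelling magnets \cite{MLD}; see the discussion in \cite{IP}.

With finitely many particles, \eqref{eq:CM} is the integrable system of
Calogero \cite{Calogero} and Moser \cite{Moser}. It is solved by the
projection method of Olshanetsky and Perelomov \cite{OP} and of Kazhdan,
Kostant and Sternberg \cite{KKS}, and its particles become free at large
times. At positive density the particles cannot separate, and the relevant
objects are collective waves. Polychronakos \cite{Poly} and Abanov,
Bettelheim and Wiegmann \cite{ABW} studied such waves in formal continuum
limits. On the lattice itself, Ingimarson and Pego \cite{IP} found an exact
solitary wave for each speed $|c|>\pi$. They also derived the
Benjamin--Ono (BO) equation as a long-wave limit, which Wright
\cite{Wright} justified. Solitary waves for other forces of infinite range
were constructed in \cite{IP2,HMM}.

The soliton resolution conjecture predicts that solitary waves and
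dispersive radiation account for the whole solution at large times. For the
Toda lattice, it has been proved by Riemann--Hilbert methods for data in
weighted spaces; see Kamvissis \cite{Kamvissis}, Kr\"uger and Teschl
\cite{KT}, and Lin, Yan and Zhang \cite{LYZ}. Friesecke and Pego \cite{FP}
proved the stability of small solitary waves in nearest-neighbor chains.
Mizumachi \cite{Mizumachi} treated these waves, and all Toda solitons, in
the energy space.

For nonlocal equations on the line, progress has come from G\'erard's
explicit formula \cite{Gerard}. Gassot, G\'erard and Miller \cite{GGM}
proved soliton resolution for BO with decaying data. Gassot and G\'erard
\cite{GG} treated infinite sums of solitons, and Pan and Tian \cite{PT}
treated integrable data of low regularity. Frank and Read \cite{FR} recently
reached all $L^2$ data, for which the radiation requires a phase
correction. G\'erard and Lenzmann \cite{GL} obtained a resolution without
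radiation for half-wave maps.

These results do not apply to \eqref{eq:CM}, since the BO approximation
concerns small, long, unidirectional waves on a finite time scale. Three
problems for the lattice have therefore remained open. Ingimarson and Pego
\cite[Section~1]{IP} point out that their family is not known to contain
all solitary waves. They also leave its stability for future research.
Finally, to our knowledge, soliton resolution has not been proved for
\eqref{eq:CM}, even for small or compactly supported perturbations of an
equilibrium.

We solve these three problems in the energy space, with no assumption of
smallness, decay or genericity.

\subsection{Main results}\label{subsec:main}
Write
$$
 q_j=x_j-j,\qquad r_j=q_{j+1}-q_j,\qquad p_j=\dot x_j,\qquad \vv=(r,p).
$$
The energy space $\cE$ consists of the real states $(x,p)$ with
$r,p\in\ell^2(\Z)$ and $r_j>-1$ for all $j$. The displacement $q$ may be
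unbounded. With $r_{j,m}=(q_{j+m}-q_j)/m$ for $m\ne0$, the energy is
$$
 E=\frac12\sum_jp_j^2+\sum_j\sum_{m\ge1}\frac{V(r_{j,m})}{m^2},
 \qquad V(s)=\frac1{(1+s)^2}-1+2s.
$$
By Lemma~\ref{lem:flow}, \eqref{eq:CM} defines a global flow on $\cE$ which
conserves $E$.

For $|c|>\pi$, let $s_c$ be the inverse of the increasing function
$$
 N_c(s)=s+\frac1\pi\arctan\frac{(c^2-\pi^2)s}{\pi}.
$$
After translations in space and time, \cite[Theorem~1]{IP} states that
\begin{equation}\label{eq:wave}
 x_j(t)=b+ct+s_c(j-y-ct),\qquad b,y\in\R,
\end{equation}
solves \eqref{eq:CM}. For this solution $\vv_j(t)=\Sol_c(j-y-ct)$, where
$$
 \Sol_c(\xi)=\bigl(s_c(\xi+1)-s_c(\xi)-1,\ c-cs_c'(\xi)\bigr).
$$

Inner products are linear in the first variable, and $\|\cdot\|_s$ is the
norm of $\ell^s$. Sequences are multiplied entrywise, and scalars are
identified with constant sequences. The symbol $\delta$ denotes both the
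standard basis vectors and point masses. We put
$\widehat f(\theta)=(2\pi)^{-1/2}\sum_jf_je^{-ij\theta}$ for
$0<\theta<2\pi$, and let $D$ be the Fourier multiplier $\theta$. Set
$$
 \omega(\theta)=\pi\theta-\frac{\theta^2}2,\qquad
 \cA=\frac{\omega(D)}{1-e^{iD}},\qquad \cW(r,p)=p+i\cA r.
$$
The operator $\cA$ is bounded and invertible, and it preserves real
sequences. Hence $\cW$ is a real-linear isomorphism from $\ell^2(\Z;\R^2)$
onto $\ell^2(\Z;\C)$. It conjugates the linearized flow to
$e^{-it\omega(D)}$.

To a state in $\cE$ we attach the Lax matrix $L$ and a vector $w\in\ell^2$:
$$
 L_{jj}=p_j,\quad L_{jk}=\frac{i}{x_j-x_k}\ \ (j\ne k),\qquad
 w=p+iu,\quad u_j=\sum_{k\ne j}\frac1{x_j-x_k}.
$$
Conditionally convergent sums are taken symmetrically. The operator $L$ is
bounded and self-adjoint, with essential spectrum $[-\pi,\pi]$. Let $(c_n)$
list its eigenvalues outside this interval; the list may be empty, finite
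or infinite. Let $\mu$ be the spectral measure of $w$ for $L$, and let
$\phi_n$ be the orthogonal projection of $w$ onto $\ker(L-c_n)$.

The first theorem describes these spectral data.

\begin{theorem}[The spectrum of the Lax matrix]\label{thm:spectrum}
Let $(x,p)\in\cE$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The spectrum of $L$ is simple. The part of $L$ in $(-\pi,\pi)$ is
unitarily equivalent to multiplication by $\lambda$ on $L^2(-\pi,\pi)$.
\item There is $0\le\varrho\in L^1(-\pi,\pi)$ such that
$\mu=\sum_n(c_n^2-\pi^2)\delta_{c_n}+\varrho\,d\lambda$, and
\begin{equation}\label{eq:sumrule}
 2E=\sum_n(c_n^2-\pi^2)+\int_{-\pi}^\pi\varrho\,d\lambda.
\end{equation}
\item For each $n$ there are unique $b_n\in\R$ and $g_n\in\ell^2$ with
$g_n\perp\phi_n$ and
\begin{equation}\label{eq:center}
 (x-\zeta_n)\phi_n=i+g_n,\qquad \zeta_n=b_n-\frac{ic_n}{c_n^2-\pi^2}.
\end{equation}
\end{enumerate}
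\end{theorem}

The phase of the radiation is expressed through the initial data as
follows. Let $\beta_\pm$ be the continuous functions on $\R$ with
$\beta_\pm(0)=0$ and slope $p_j(0)\mp\pi r_j(0)$ on $(j,j+1)$. Define
\begin{equation}\label{eq:Theta}
\begin{gathered}
 \Theta(t,\theta)=\Bigl(1-\frac\theta{2\pi}\Bigr)\beta_+(-\theta t)
 +\frac\theta{2\pi}\,\beta_-\bigl((2\pi-\theta)t\bigr),\\
 G(t)=e^{-it\omega(D)+i\Theta(t,D)}.
\end{gathered}
\end{equation}

\begin{theorem}[Soliton resolution in the energy space]\label{thm:resolution}
Consider a solution of \eqref{eq:CM} with initial state in $\cE$, and let
$c_n,b_n,\varrho$ be the spectral data of that state. There are
$h_\pm\in\ell^2$ with $|\widehat h_\pm(\pi-\lambda)|^2=\varrho(\lambda)$,
and real functions $y_n(t)=c_nt+O(|t|^{1/2})$, such that
\begin{equation}\label{eq:resolution}
 \lim_{N\to\infty}\limsup_{t\to\pm\infty}
 \Bigl\|\vv(t)-\sum_{n\le N}\Sol_{c_n}(\cdot-y_n(t))
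 -\cW^{-1}G(t)h_\pm\Bigr\|_2=0.
\end{equation}
Moreover, as $|t|\to\infty$,
\begin{gather}
 \Bigl\|\vv(t)-\sum_n\Sol_{c_n}(\cdot-y_n(t))\Bigr\|_\infty\to0,
 \label{eq:uniform}\\
 \sup_{|j-y_n(t)|\le R}
 \bigl|x_j(t)-b_n-c_nt-s_{c_n}(j-y_n(t))\bigr|\to0
 \label{eq:positions}
\end{gather}
for every $n$ and $R\ge1$. If $r(0),p(0)\in\ell^1$, then
\eqref{eq:resolution} holds with $e^{-it\omega(D)}$ in place of $G(t)$,
after a change of the phase of $\widehat h_\pm$.
\end{theorem}

\begin{re}
By \eqref{eq:positions}, the $n$th wave is centered on the same line
$x=b_n+c_nt$ in the past and in the future. Thus neither the other waves
nor the radiation shift it in physical space. The function $y_n$ only
records which particles lie near this line.
\end{re}

\begin{re}
Infinitely many waves can occur. Take $r=0$ and $p_j=(1+|j|)^{-3/4}$. Let
$g$ range over the $L^2$ unit sphere of a finite-dimensional subspace of
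$C_c^\infty(0,1)$, and put $\widehat f(\theta)=\sqrt Ng(N\theta)$. Then
$\langle(L-\pi)f,f\rangle\ge C^{-1}N^{-3/4}-N^{-1}>0$ for large $N$, and
the min--max principle applies. The order of the limits in
\eqref{eq:resolution} is the one used for infinite soliton sums in
\cite{GG,FR,GL}.
\end{re}

\begin{re}
The phase correction is needed in general. Take $p=0$ and
$r_j=(1+|j|)^{-1}$. The inequality of Montgomery and Vaughan \cite{MV}
bounds the norm of the matrix $\bigl((x_j-x_k)^{-1}\bigr)_{j\ne k}$ by
$\pi/\inf_j(x_{j+1}-x_j)$. Hence there are no solitary waves, and
$h_+\ne0$ by \eqref{eq:sumrule}. Since $\Theta(t,\theta)-\pi\log t$
converges for each $\theta$, the solution is not asymptotic to any linear
solution. The correction found for BO in \cite{FR} involves one primitive
of the data. The two primitives in \eqref{eq:Theta} correspond to the two
directions in which sound travels.
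\end{re}

The last theorem answers the two questions about solitary waves from
\cite{IP}.

\begin{theorem}[Uniqueness and stability of solitary waves]\label{thm:stability}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Consider a solution in $\cE$ for which
$\{\vv_{\cdot+j(t)}(t):t\ge0\}$ is precompact in $\ell^2$ for some integers
$j(t)$. Then it is an equilibrium or one of the waves \eqref{eq:wave}. In
particular, there are no other traveling waves of finite energy.
\item Let $|c|>\pi$ and $\eps>0$. There is $\eps_0>0$ such that every
solution in $\cE$ with $\inf_y\|\vv(0)-\Sol_c(\cdot-y)\|_2<\eps_0$
satisfies
$$
 \sup_{t\in\R}\,\inf_{y\in\R}\|\vv(t)-\Sol_c(\cdot-y)\|_2\le\eps.
$$
Moreover, there are a speed $c'$ with $|c'-c|<\eps$ and a function
$y(t)=c't+O(|t|^{1/2})$ such that
$$
 \lim_{|t|\to\infty}\ \sum_{|j|\ge(\pi+\eps)|t|}
 |\vv_j(t)-\Sol_{c'}(j-y(t))|^2=0.
$$
\end{enumerate}
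\end{theorem}

\subsection{Plan of the proofs}\label{subsec:plan}
The vector $w$ is transported by the unitary propagator of the Lax pair, so
the measure $\mu$ is conserved. We split $w$ according to $\mu$ and follow
each atom through the action of the position operator on its eigenvector.
This scheme is due, for BO, to \cite{GGM,GG,PT}. In particular,
\eqref{eq:atom} below is a lattice form of the eigenvector identity in
\cite[Section~5]{PT}, and the formula for the atoms of $\mu$ corresponds to
Wu's identity \cite{Wu}. The first-order equation $w=i/(x-\zeta)$ for a
single wave is a case of Wojciechowski's B\"acklund transformation
\cite{Woj}, also used in \cite{ABW,IP}.

For Theorem~\ref{thm:spectrum}, we commute $L$ with the resolvent of the
position operator and take traces. This shows that the spectral projection
of a Lebesgue null set has finite rank. A second formula computes the rank
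and gives a nonpositive number inside $(-\pi,\pi)$.

For the radiation, we show that two solutions whose data agree on a
half-line have the same asymptotic phase, up to a function of $j/t$. We
apply this once on each side and so compare a given solution with an
equilibrium through an intermediate solution of small energy. The phase is
then determined by the displacement of the small solution, which follows
d'Alembert's formula in the mean.

The paper is organized as follows. Section~\ref{sec:lax} constructs the
flow and extends the projection method to $\cE$. Section~\ref{sec:trace}
proves Theorem~\ref{thm:spectrum}, and Section~\ref{sec:solitons} extracts
the solitary waves. Section~\ref{sec:comparison} proves the comparison
principle. Theorems~\ref{thm:resolution} and~\ref{thm:stability} are proved
in Sections~\ref{sec:phase} and~\ref{sec:stability}.

\section{The Lax matrix and the projection formula}\label{sec:lax}
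Put $X=\diag(x_j)$ and $x_{jk}=x_j-x_k$. The Lax matrix of an equilibrium
is $L_0=\pi-D$. Implicit constants may depend on an upper bound for $E$. We
say that states \emph{converge locally} if their energies are bounded and
each $x_j$ and $p_j$ converges.

\begin{lemma}\label{lem:flow}
Equation \eqref{eq:CM} defines a global continuous flow on $\cE$ which
conserves $E$, and
\begin{equation}\label{eq:q-bound}
 |q_j(t)-q_0(0)|\lesssim(1+|j|+|t|)^{1/2}.
\end{equation}
On $\cE$ one has $|x_{jk}|\asymp|j-k|$ and $E\asymp\|\vv\|_2^2$. Moreover,
\begin{equation}\label{eq:basic}
 u=\cA r+\cQ(r),\qquad \|\cQ(r)\|_{3/2}\lesssim\|r\|_2^2,\qquad
 \|(L-L_0)f\|_2\lesssim\|f\|_4.
\end{equation}
The vector $u\in\ell^2$ and the Hilbert--Schmidt operator $L-L_0$ are $C^1$
functions of $\vv$. A local limit of states belongs to $\cE$. Under local
convergence, $w$ and $\cQ(r)$ converge entrywise and $L$ converges
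strongly.
\end{lemma}
\begin{proof}
Since $r_{j,m}$ is an average of $|m|$ consecutive entries of $r$,
\begin{equation}\label{eq:average}
 \|r_{\cdot,m}\|_s\le|m|^{1/s-1/2}\|r\|_2,\qquad 2\le s\le\infty.
\end{equation}
The function $V$ tends to infinity at both ends of $(-1,\infty)$, and
$V(s)\asymp s^2$ on compact subsets. The terms with $m=1$ in $E$ therefore
give $|x_{jk}|\asymp|j-k|$, and then $E\asymp\|\vv\|_2^2$.
Equation \eqref{eq:CM} consists of $\dot x_0=p_0$ and
\begin{equation}\label{eq:system}
 \dot r_j=p_{j+1}-p_j,\qquad
 \dot p_j=\sum_{m\ge1}\frac{V'(r_{j,m})-V'(r_{j-m,m})}{m^3}.
\end{equation}
This is a smooth vector field on the open subset $\{r_j>-1\}$ of
$\ell^2\times\ell^2$. Summation by parts gives $\dot E=0$. Solutions thus
remain bounded and away from the boundary, so they are global.

To prove \eqref{eq:q-bound}, let $\bar q$ be the average of
$q_0,\dots,q_{n-1}$, where $n=1+\lfloor|t|\rfloor$. Then
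$|\dot{\bar q}|\lesssim n^{-1/2}$ and $|q_j-\bar q|\lesssim(|j|+n)^{1/2}$
at all times, which gives the bound.

Next, for $m\ne0$,
$$
 (L-L_0)_{j,j+m}=\frac{i\,r_{j,m}}{m(1+r_{j,m})},\qquad
 u_j=\sum_{m\ne0}\frac{r_{j,m}}m-\sum_{m\ne0}\frac{r_{j,m}^2}{m(1+r_{j,m})}.
$$
The first sum is $(\cA r)_j$, because
$\sum_{m\ne0}(1-e^{im\theta})m^{-2}=\omega(\theta)$. The remaining term
defines $\cQ(r)$. Estimate \eqref{eq:average} with $s=3$ and $s=4$ gives
\eqref{eq:basic}, and $s=2$ gives the Hilbert--Schmidt bound. The same
estimates apply to the derivatives in $\vv$. The statements about local
limits follow from Fatou's lemma and dominated convergence, since
$|r_{j,m}|\lesssim|m|^{-1/2}$.
\end{proof}

Define the bounded self-adjoint operator $B$ and the unitary propagator $U$
by
$$
 (Bf)_j=\sum_{k\ne j}\frac{f_j-f_k}{x_{jk}^2},\qquad
 i\dot U(t)=B(t)U(t),\qquad U(0)=I.
$$
Along a solution we abbreviate $U(t)$ to $U$. Outside differential
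equations, other objects without a time argument refer to $t=0$.

\begin{lemma}\label{lem:lax}
One has $\|w\|_2^2=2E$, $w(t)=Uw$ and $L(t)=ULU^*$.
\end{lemma}
\begin{proof}
For $j\ne k$,
$u_j-u_k=2x_{jk}^{-1}-x_{jk}\sum_{l\ne j,k}(x_{jl}x_{kl})^{-1}$. The sum of
$(x_{jk}x_{jl}x_{kl})^{-1}$ over $k$ and $l$ converges absolutely and
vanishes by antisymmetry. Hence $(Bu)_j=2\sum_{k\ne j}x_{jk}^{-3}$, that
is, $\dot p=Bu$. Termwise differentiation gives $\dot u=-Bp$, so
$i\dot w=Bw$.

A finitely supported variation $\xi$ of $x$ changes $u$ by $-B\xi$ to first
order. It therefore changes both $\frac12\|w\|_2^2$ and $E$ by
$-\langle Bu,\xi\rangle$. The corresponding variations of $r$ are dense in
$\ell^2$. The two $C^1$ functionals agree at $r=0$, so they agree on the
convex set $\{r_j>-1\}$.

The Lax equation $\dot L=-i[B,L]$ is Moser's computation \cite{Moser}, and
all sums in it converge absolutely. Indeed,
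$[B,L]_{jj}=2i\sum_{l\ne j}x_{jl}^{-3}$, while for $j\ne k$
$$
 [B,L]_{jk}=\frac{p_j-p_k}{x_{jk}^2}
 +i\sum_{l\ne j,k}\Bigl(\frac{x_{jl}^{-2}-x_{lk}^{-2}}{x_{jl}+x_{lk}}
 -\frac1{x_{jl}^2x_{lk}}+\frac1{x_{jl}x_{lk}^2}\Bigr),
$$
and each summand is zero.
\end{proof}

\begin{lemma}\label{lem:projection}
The operators $U,U^*$ preserve $\Dom X\subset\ell^1$, and
\begin{equation}\label{eq:projection}
 U^*X(t)U=X+tL.
\end{equation}
If $f,g\in\ell^2$ and $\alpha\in\C$ satisfy $xf=g+\alpha$, then
\begin{equation}\label{eq:transport}
 x(t)\,Uf=U(g+tLf)+\alpha.
\end{equation}
\end{lemma}
\begin{proof}
At each time $i[B,X]=L-\diag(p_j)$. Hence $B(t)$ is a norm-continuous
family of bounded operators on $\Dom X$, and $U$ is invertible on this
space. There the derivative of $U^*X(t)U$ is $U^*L(t)U=L$, which proves
\eqref{eq:projection}.

Since $\sum_j(Bf)_j=0$ for $f\in\ell^1$, both $U$ and $U^*$ preserve the
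sum of the entries on $\Dom X$. Thus $v=U^*\delta_j$ satisfies
$(X+tL)v=x_j(t)v$ and $\sum_kv_k=1$. It follows that
$x_j(t)\langle f,v\rangle=\langle g+tLf,v\rangle+\alpha$, which is
\eqref{eq:transport}.
\end{proof}

We use the following standard fact \cite[Theorems VIII.20 and VIII.25]{RS}.
If self-adjoint operators $J_l$ converge to $J$ on a common core, then
$\chi(J_l)\to\chi(J)$ strongly for every bounded continuous $\chi$.

\begin{lemma}\label{lem:velocity}
Let $f\in\ell^2$ have spectral measure $\mu_f$ for $L$, and let
$\chi\in C_c(\R)$. As $t\to+\infty$,
\begin{equation}\label{eq:velocity}
 \|U\chi(L)f-\chi(\cdot/t)Uf\|_2\to0,\qquad
 \sum_j|(Uf)_j|^2\delta_{j/t}\to\mu_f\ \text{ narrowly}.
\end{equation}
If $\mu_f$ has no atoms, then
\begin{equation}\label{eq:wavenumber}
 \|Uf\|_\infty\to0,\qquad \|e^{iD}Uf-Ue^{i(\pi-L)}f\|_2\to0.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:projection}, $U^*\chi(X(t)/t)U=\chi(L+X/t)\to\chi(L)$
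strongly. By \eqref{eq:q-bound}, $\chi(x_j(t)/t)-\chi(j/t)\to0$ uniformly
in $j$. This proves \eqref{eq:velocity}, since all the measures have mass
$\|f\|_2^2$.

If $\mu_f$ has no atoms, narrow convergence gives $\|Uf\|_\infty\to0$. Then
$ULf-L_0Uf=(L(t)-L_0)Uf\to0$ by \eqref{eq:basic}. The same applies to
$L^nf$, so $UL^nf-L_0^nUf\to0$ for every $n$. Summing the exponential
series completes the proof.
\end{proof}

\section{A local trace formula and the spectrum}\label{sec:trace}
For $z\in\C\setminus\{x_j\}$, put
$$
 R_z=(X-z)^{-1},\qquad e_z=\frac1{x-z}\in\ell^2,\qquad
 M(z)=\sum_j\frac1{x_j-z}.
$$
Fix a real number $a\notin\{x_j\}$. Whenever $\sigma$ appears, we take
$z=a+i\sigma$.

\begin{lemma}\label{lem:ez}
With $\rho_z=(w-ie_z)e_z$, one has
\begin{gather}
 Le_z=iM(z)e_z+\rho_z,\qquad
 [L,R_z]=i\langle\cdot,e_{\bar z}\rangle e_z-iR_z^2,\label{eq:ez}\\
 M'=M^2+\pi^2+2\sum_j\frac{u_j}{x_j-z}.\label{eq:riccati}
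\end{gather}
As $|\sigma|\to\infty$,
\begin{equation}\label{eq:ez-limits}
 M(z)=i\pi\sgn\sigma+O(|\sigma|^{-1/2}),\qquad z\rho_z\to-w,\qquad
 |\sigma|^{1/2}e_z\rightharpoonup0,
\end{equation}
where the last two limits are strong and weak limits in $\ell^2$.
\end{lemma}
\begin{proof}
Partial fractions give
\begin{equation}\label{eq:hilbert}
 \sum_{k\ne j}\frac{(e_z)_k}{x_{jk}}=(e_z)_j\bigl(u_j+M(z)-(e_z)_j\bigr),
\end{equation}
which is the first identity in \eqref{eq:ez}. The second is checked
entrywise. Since $|q_j|\le C(1+|j|)^{1/2}$, comparison with
$\sum_j(j-z)^{-1}=-\pi\cot\pi z$ gives the asymptotics of $M$. The other
limits follow because $\|e_z\|_2=O(|\sigma|^{-1/2})$, while $ze_z\to-1$
entrywise with a uniform bound.

Multiply \eqref{eq:hilbert} by $(e_z)_j$ and sum over $j$. The left side
gives zero, since the matrix $(x_{jk}^{-1})$ is bounded and antisymmetric.
The right side is half the derivative of $2\sum_ju_j(e_z)_j+M^2-M'$. This
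function is therefore constant, and $\sigma\to\infty$ gives
\eqref{eq:riccati}.
\end{proof}

\begin{lemma}\label{lem:trace}
If a bounded operator $P$ commutes with $L$, then
\begin{equation}\label{eq:trace}
 \Tr(PR_z^2)=\langle Pe_z,e_{\bar z}\rangle.
\end{equation}
Consequently, for $\Sigma>0$,
\begin{equation}\label{eq:poisson}
 \sum_j\frac{2\Sigma\,P_{jj}}{(x_j-a)^2+\Sigma^2}
 =\int_{-\Sigma}^\Sigma\langle Pe_z,e_{\bar z}\rangle\,d\sigma.
\end{equation}
\end{lemma}
\begin{proof}
The operator $Y=PR_z$ is Hilbert--Schmidt, and $[L,Y]=P[L,R_z]$ is trace
class by \eqref{eq:ez}. The Weyl--von Neumann theorem
\cite[Theorem X.2.1]{Kato} gives $L=L_1+L_2$, where $L_1$ is diagonal in
some orthonormal basis and $L_2$ is Hilbert--Schmidt. Then $[L_2,Y]$ is
trace class with trace zero. Hence $[L_1,Y]$ is trace class too, and its
diagonal in that basis vanishes. Thus $\Tr[L,Y]=0$, which is
\eqref{eq:trace}. Integration in $\sigma$ gives \eqref{eq:poisson}.
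\end{proof}

\subsection{Proof of Theorem~\ref{thm:spectrum}: the spectrum of the Lax matrix}
\begin{proof}
Let $P$ project onto the orthogonal complement of the cyclic subspace of
$e_a$. By \eqref{eq:trace}, $\Tr(PR_a^2P)=0$. Since $R_a$ is self-adjoint
and injective, $P=0$. Hence the spectrum is simple.

Now let $P=\one_F(L)$, where $F$ is a Borel set at positive distance from
$\{-\pi,\pi\}$. For large $|\sigma|$, Lemma~\ref{lem:ez} gives
$Pe_z=(L-iM(z))^{-1}P\rho_z$, with the inverse taken on the range of $P$.
Therefore
\begin{equation}\label{eq:Pez}
 zPe_z\to-(L\pm\pi)^{-1}Pw\qquad\text{as }\sigma\to\pm\infty.
\end{equation}
If $P$ has finite rank, multiply \eqref{eq:trace} by $z^2$ and let
$\sigma\to\infty$ to obtain
\begin{equation}\label{eq:rank}
 \rank P=\int_F\frac{d\mu(\lambda)}{\lambda^2-\pi^2}.
\end{equation}
The choice $F=\{c_n\}$ gives $\mu(\{c_n\})=c_n^2-\pi^2$.

Let $\chi\in C_c(-\pi,\pi)$. Since $\chi(L)-\chi(L_0)$ is compact,
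$\chi(L)_{jj}\to(2\pi)^{-1}\int\chi$ as $|j|\to\infty$. The weights in
\eqref{eq:poisson} tend to zero as $\Sigma\to\infty$, and their sum
$2\Ima M(a+i\Sigma)$ tends to $2\pi$. Hence
\begin{equation}\label{eq:lebesgue}
 \int_\R\langle\chi(L)e_z,e_{\bar z}\rangle\,d\sigma
 =\int_{-\pi}^\pi\chi\,d\lambda.
\end{equation}
By \eqref{eq:Pez}, the left side defines a locally finite measure on
$(-\pi,\pi)$. Thus \eqref{eq:lebesgue} also holds for $\chi=\one_F$ when
$F$ is a Borel set with closure in $(-\pi,\pi)$. For such $F$, $P=0$ implies
$|F|=0$. Conversely, if $|F|=0$, then \eqref{eq:poisson},
\eqref{eq:lebesgue} and \eqref{eq:Pez} give
$$
 \sum_j\frac{2\Sigma^2P_{jj}}{(x_j-a)^2+\Sigma^2}
 =-\Sigma\int_{|\sigma|>\Sigma}\langle Pe_z,Pe_{\bar z}\rangle\,d\sigma=O(1).
$$
By monotone convergence, $P$ has finite rank. The right side of
\eqref{eq:rank} is nonpositive, so $P=0$. Together with simplicity, this
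proves (i).

Suppose that $L\phi=\pm\pi\phi$. By \eqref{eq:ez} and
\eqref{eq:ez-limits},
$$
 z\langle\rho_z,\phi\rangle=z(\pm\pi-iM(z))\langle e_z,\phi\rangle\to0
 \qquad\text{as }\sigma\to\mp\infty.
$$
Hence $\langle w,\phi\rangle=0$, and $\mu$ has no atom at $\pm\pi$. Since
$\mu(\R)=2E$, part (ii) follows.

For (iii), drop the index $n$ and put
$A=c^2-\pi^2=\|\phi\|_2^2=\langle\phi,w\rangle$. By \eqref{eq:Pez},
\begin{equation}\label{eq:boundary}
 z\langle\phi,e_{\bar z}\rangle\to-\frac A{c\mp\pi}
 \qquad\text{as }\sigma\to\pm\infty.
\end{equation}
Let $\sigma\to+\infty$, and set
$$
 \alpha_z=\frac{i\langle\phi,e_{\bar z}\rangle}{iM(z)-c},\qquad
 f_z=-z^2(R_z\phi-\alpha_ze_z)-z\phi.
$$
Then $z\alpha_z\to i$, so $f_z\to x\phi-i$ entrywise. By \eqref{eq:ez},
$$
 (L-c)f_z=iz^2R_z^2\phi+z^2\alpha_z\rho_z\to i(\phi-w)
 \qquad\text{in }\ell^2.
$$
As $c$ is isolated and simple, the component of $f_z$ orthogonal to $\phi$
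converges in $\ell^2$ to some $g$. Entrywise convergence then forces the
coefficient of $\phi$ to converge to some $\zeta$. We obtain
\begin{equation}\label{eq:g}
 x\phi-i=\zeta\phi+g,\qquad g\perp\phi,\qquad (L-c)g=i(\phi-w).
\end{equation}
The first two conditions determine $\zeta$ and $g$. It remains to compute
$\Ima\zeta$. The real sequence
$$
 \chi_\sigma=\frac{\sigma^2}{(x-a)^2+\sigma^2}
 =\frac\sigma{2i}(e_z-e_{\bar z})
$$
tends boundedly to $1$, and $\langle\phi,\chi_\sigma\rangle\to c$ by
\eqref{eq:boundary}. Therefore
$$
 A\Ima\zeta=\lim_{\sigma\to\infty}\Ima\langle\chi_\sigma(x\phi-i),\phi\rangle
 =-\lim_{\sigma\to\infty}\Rea\langle\chi_\sigma,\phi\rangle=-c.\qedhere
$$
\end{proof}

\section{Eigenvectors and solitary waves}\label{sec:solitons}
For $|c|>\pi$, put $\kappa=\pi/(c^2-\pi^2)$ and $\eta=c/(c^2-\pi^2)$.
Differentiating $N_c$ gives
\begin{equation}\label{eq:profile}
 c-cs_c'=\frac{\eta}{s_c^2+\eta^2}.
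\end{equation}
In particular, $\Sol_c(\xi)=O(\xi^{-2})$ at infinity, and
$|\Sol_c|\le C(c^2-\pi^2)$ with an absolute constant $C$.

\begin{prop}\label{prop:one}
Let $(x,p)\in\cE$, $|c|>\pi$, $b\in\R$ and $\zeta=b-i\eta$. Then
$w=ie_\zeta$ if and only if, for some $y\in\R$,
\begin{equation}\label{eq:state}
 x_j=b+s_c(j-y),\qquad \vv_j=\Sol_c(j-y)\qquad(j\in\Z).
\end{equation}
As $b$ and $y$ vary, these are exactly the states for which $\mu$ is a
nonzero point mass at $c$. They satisfy $2E=c^2-\pi^2$.
\end{prop}
\begin{proof}
Suppose that $w=ie_\zeta$. After a translation we may take $b=0$. Since
$\rho_\zeta=0$, the vector $w$ is an eigenvector with eigenvalue
$c'=iM(\zeta)$. Theorem~\ref{thm:spectrum} gives $|c'|>\pi$ and
$c'/(c'^2-\pi^2)=\eta$, so $c'=c$. Thus $\mu$ is a point mass at $c$.

Now $2u=e_\zeta+e_{\bar\zeta}$, $M(\zeta)=-ic$ and $M(\bar\zeta)=ic$. By
partial fractions, \eqref{eq:riccati} becomes
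$$
 M'-M^2=\pi^2+\frac{2zM+2c\eta}{z^2+\eta^2}.
$$
Write $M=-T'/T$, where $T$ is a real entire function whose zeros are
exactly the $x_j$. Then
$$
 (z^2+\eta^2)(T''+\pi^2T)-2zT'+2c\eta T=0.
$$
Since $c\eta=1+\pi\kappa$ and $\pi\eta=c\kappa$, the functions
$e^{\pm i\pi z}(z\mp i\kappa)$ form a basis of solutions. On $\R$, the
function $T$ is therefore a multiple of
$|z-i\kappa|\sin\bigl(\pi(N_c(z)+y)\bigr)$ for some real $y$. After changing
$y$ by an integer, we get $N_c(x_j)=j-y$. The formula for $p=\Rea w$
follows from \eqref{eq:profile}. This proves \eqref{eq:state}.

Next, suppose that $\mu$ is a nonzero point mass at $c$. Then $w=\phi$ in
\eqref{eq:g}, so $g=0$ and $w=ie_{b'-i\eta}$ for some $b'\in\R$.

Finally, the state \eqref{eq:state} evolves by \eqref{eq:wave}, so
$w_{j+l}(l/c)=w_j(0)$ for all integers $l$. By \eqref{eq:velocity}, $\mu$
is a point mass at $c$. Hence $w=ie_{b'-i\eta}$, and comparison of $\Rea w$
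with \eqref{eq:profile} gives $b'=b$. The energy is given by
\eqref{eq:sumrule}.
\end{proof}

Let $\Hac$ be the spectral subspace of $L$ for $(-\pi,\pi)$. By
Theorem~\ref{thm:spectrum}, $w=\sum_n\phi_n+\wac$ with $\wac\in\Hac$. Let
$j_n(t)$ be the first index $j$ with $x_j(t)\ge b_n+c_nt$, and define
$$
 y_n(t)=j_n(t)-N_{c_n}\bigl(x_{j_n(t)}(t)-b_n-c_nt\bigr).
$$
Then $y_n(t)-j_n(t)$ is bounded, and $y_n(t)=c_nt+O(|t|^{1/2})$ by
\eqref{eq:q-bound}.

\begin{prop}\label{prop:solitons}
As $t\to+\infty$, \eqref{eq:uniform} and \eqref{eq:positions} hold, and
$$
 \lim_{N\to\infty}\limsup_{t\to+\infty}
 \Bigl\|\vv(t)-\sum_{n\le N}\Sol_{c_n}(\cdot-y_n(t))-\cW^{-1}U\wac\Bigr\|_2=0.
$$
\end{prop}
\begin{proof}
Applying \eqref{eq:transport} to \eqref{eq:center} gives
\begin{equation}\label{eq:atom}
 U\phi_n=\frac{i+Ug_n}{x(t)-c_nt-\zeta_n}.
\end{equation}
The spectral measure of $g_n$ has no atom at $c_n$. By \eqref{eq:velocity},
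$Ug_n$ tends to zero on each window $|j-y_n(t)|\le R$. The denominator has
modulus comparable to $1+|j-y_n(t)|$. Hence
\begin{equation}\label{eq:atom-limit}
 \Bigl\|U\phi_n-\frac i{x(t)-c_nt-\zeta_n}\Bigr\|_2\to0.
\end{equation}
In addition, $\|U\wac\|_\infty\to0$, and the tails of $\sum_nU\phi_n$ are
small in $\ell^2$ uniformly in $t$.

Let $\vv^n(t)=(r^n(t),p^n(t))$ and $w^n(t)$ belong to the state
\eqref{eq:state} with speed $c_n$ and $y=y_n(t)$. Its energy is at most
$E$, so
$\|\vv^n\|_\infty+\|\cQ(r^n)\|_{3/2}\lesssim c_n^2-\pi^2$. These bounds are
summable in $n$. We claim that \eqref{eq:uniform} and \eqref{eq:positions}
hold, and that
\begin{equation}\label{eq:Q-limit}
 \Bigl\|\cQ(r(t))-\sum_n\cQ(r^n(t))\Bigr\|_\infty\to0.
\end{equation}

It suffices to check these statements at arbitrary indices $j_l$ and times
$t_l\to\infty$, along a subsequence. We may assume that the states
$\bigl(x_{j_l+\cdot}(t_l)-x_{j_l}(t_l),\,p_{j_l+\cdot}(t_l)\bigr)$ converge
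locally, and that one of the following two cases occurs.

In the first case, $|j_l-y_n(t_l)|\to\infty$ for every $n$. By
\eqref{eq:atom-limit}, the limit state has $w=0$, so it is an equilibrium.
Each term in \eqref{eq:uniform} and \eqref{eq:Q-limit} then tends to zero
at $j_l$.

In the second case, $b_n+c_nt_l-x_{j_l}(t_l)\to b$ for one $n$, and the
other waves escape to infinity. By \eqref{eq:atom-limit}, the limit state
has $w=ie_\zeta$ with $\zeta=b+i\Ima\zeta_n$. By
Proposition~\ref{prop:one}, it has the form \eqref{eq:state} with $c=c_n$.
The definition of $y_n$ gives $y_n(t_l)-j_l\to y$. Thus the solution and
the $n$th wave have the same local limit. This proves the claim.

The sequence in \eqref{eq:Q-limit} is bounded in $\ell^{3/2}$, so it tends
to zero in $\ell^2$. By \eqref{eq:positions}, \eqref{eq:atom-limit} and
Proposition~\ref{prop:one}, we also have $\|U\phi_n-w^n(t)\|_2\to0$. Since
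$\cW\vv=w-i\cQ(r)$ for every state,
\begin{align*}
 \cW\Bigl(\vv(t)-\sum_{n\le N}\vv^n\Bigr)-U\wac
 ={}&\sum_{n\le N}(U\phi_n-w^n)-i\Bigl(\cQ(r(t))-\sum_n\cQ(r^n)\Bigr)\\
 &+\sum_{n>N}\bigl(U\phi_n-i\cQ(r^n)\bigr).
\end{align*}
The first line on the right tends to zero as $t\to\infty$. The second tends
to zero as $N\to\infty$, uniformly in $t$.
\end{proof}

\section{Solutions whose data agree on a half-line}\label{sec:comparison}
In this section and the next, $t\to+\infty$, $\lambda\in(-\pi,\pi)$ and
$\theta=\pi-\lambda$. The letter $I$ denotes a compact subinterval of
$(-\pi,\pi)$. For functions of $(t,\lambda)$, we write $A\approx A'$ if
$A-A'\to0$ in measure on $(-\pi,\pi)$. This relation is preserved under
multiplication by functions which remain bounded in $L^1_{\rm loc}$.

An \emph{admissible index} is a measurable integer-valued function
$j=j(t,\lambda)$, $t\ge1$, such that
$$
 |j-\lambda t|\le C\sqrt t,\qquad
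 |\{\lambda:j(t,\lambda)=n\}|\le C/t\quad(n\in\Z).
$$
The basic example is $\lfloor\lambda t\rfloor$. Every admissible index
satisfies
\begin{equation}\label{eq:sampling}
 t\int_{-\pi}^\pi|f_j|^2\,d\lambda\le C\|f\|_2^2.
\end{equation}
Let $x$ and $\tilde x$ be two solutions. If $j$ is admissible, then so is
the first index $k$ with $\tilde x_k(t)\ge x_j(t)$. This follows from
Lemma~\ref{lem:flow}, which also shows that $x_j(t)-\tilde x_k(t)$ is
bounded.

By Theorem~\ref{thm:spectrum}(i), there is a unitary map
$\cF:\Hac\to L^2(-\pi,\pi)$ which turns $L$ into multiplication by
$\lambda$. Fix one, extend it by zero on $\Hac^\perp$, and put
$$
 f^\circ=\cF^*1,\qquad \Psi=\Psi(t)=\sqrt t\,Uf^\circ.
$$

\begin{lemma}\label{lem:local}
For every admissible $j$, every $f\in\ell^2$ and every $n\in\Z$,
$$
 \sqrt t\,(Uf)_j\approx(\cF f)(\lambda)\Psi_j,\qquad
 \Psi_{j+n}\approx e^{in\theta}\Psi_j,\qquad \vv_{j+n}(t)\approx0.
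$$
\end{lemma}
\begin{proof}
By \eqref{eq:velocity} and \eqref{eq:sampling}, the first relation holds for
$f\perp\Hac$, and for $f=\chi(L)f^\circ$ with $\chi\in C_c(-\pi,\pi)$. Both
sides have $L^1$ norm at most $C\|f\|_2$, so it extends to all $f$ by
density. The second relation follows from the first and
\eqref{eq:wavenumber}, because $e^{iD}$ is the shift $f_j\mapsto f_{j+1}$.
The third follows from \eqref{eq:sampling}.
\end{proof}

\subsection{The transported half-line projection}
Let $(x,p)$ and $(\tilde x,\tilde p)$ be initial states in $\cE$ which agree
for $j\le j_0$. A tilde marks the objects attached to the second state.
Choose $a$ with $x_{j_0}<a<\min(x_{j_0+1},\tilde x_{j_0+1})$. Let $\Pi$ be
multiplication by $\one_{j\le j_0}$, and define
$$
 K(t)=U\Pi\tilde U^*,\qquad
 \tau(\lambda)=\int_\R(\cF e_z)(\lambda)\,
 \overline{(\tilde\cF\tilde e_{\bar z})(\lambda)}\,d\sigma.
$$
By \eqref{eq:Pez}, the integral converges absolutely in $L^1(I)$ for every
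$I$.

\begin{lemma}\label{lem:kernel}
For all admissible indices $j$ and $k$,
$$
 2\pi i\,\bigl(x_j(t)-\tilde x_k(t)\bigr)K_{jk}(t)
 \approx\tau\,\Psi_j\overline{\tilde\Psi_k}-1.
$$
\end{lemma}
\begin{proof}
For nonzero real $\alpha$ and $\alpha'$,
\begin{equation}\label{eq:residue}
 \int_\R\frac{d\sigma}{(\alpha-i\sigma)(\alpha'-i\sigma)}
 =\begin{cases}-2\pi/|\alpha-\alpha'|,&\alpha\alpha'<0,\\
 0,&\alpha\alpha'>0.\end{cases}
\end{equation}
The $(m,n)$ entry of $L\Pi-\Pi\tilde L$ is $i/|x_m-\tilde x_n|$ if exactly
one of $m,n$ exceeds $j_0$, and is zero otherwise. Hence
$$
 2\pi i\,(L\Pi-\Pi\tilde L)_{mn}=\int_\R(e_z)_m(\tilde e_z)_n\,d\sigma.
$$
Since $X\Pi=\Pi\tilde X$, formula \eqref{eq:projection} gives
$X(t)K-K\tilde X(t)=tU(L\Pi-\Pi\tilde L)\tilde U^*$. The vectors
$U^*\delta_j$ and $\tilde U^*\delta_k$ belong to $\ell^1$, so Fubini's
theorem yields the exact identity
\begin{equation}\label{eq:exact}
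 2\pi i\,\bigl(x_j(t)-\tilde x_k(t)\bigr)K_{jk}(t)
 =t\int_\R(Ue_z)_j\,\overline{(\tilde U\tilde e_{\bar z})_k}\,d\sigma.
\end{equation}

Fix $I$ and a large $\Sigma$, and consider first $|\sigma|\le\Sigma$. There
$e_z$ and $\tilde e_{\bar z}$ are continuous in $\ell^2$. By
\eqref{eq:sampling}, Riemann sums approximate this part of \eqref{eq:exact}
in $L^1$, uniformly in $t$. Lemma~\ref{lem:local} applies to each summand.
This part is therefore $\approx\tau_\Sigma\Psi_j\overline{\tilde\Psi_k}$,
where $\tau_\Sigma$ is the integral defining $\tau$, restricted to
$|\sigma|\le\Sigma$.

For $|\sigma|>\Sigma$, apply \eqref{eq:transport} to $xe_z=ze_z+1$ and use
\eqref{eq:ez}. This gives
$$
 (Ue_z)_j=\frac{1+t(U\rho_z)_j}{\Delta},\qquad
 \overline{(\tilde U\tilde e_{\bar z})_k}
 =\frac{1+t\overline{(\tilde U\tilde\rho_{\bar z})_k}}{\tilde\Delta},
$$
where
$$
 \Delta=x_j(t)-z-itM(z),\qquad \tilde\Delta=\tilde x_k(t)-z+it\tilde M(z).
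$$
By \eqref{eq:q-bound} and \eqref{eq:ez-limits},
$|\Delta|,|\tilde\Delta|\ge c_I(t+|\sigma|)$ for $\lambda\in I$, once
$\Sigma$ and $t$ are large. Substitute $\sigma=ts$. Dominated convergence
and \eqref{eq:residue} give
$$
 t\int_{|\sigma|>\Sigma}\frac{d\sigma}{\Delta\tilde\Delta}
 \to\int_\R\frac{ds}{(\lambda+\pi-is)(\lambda-\pi-is)}=-1.
$$
Both $\rho_z$ and $\tilde\rho_{\bar z}$ have norm $O(|\sigma|^{-1})$. By
\eqref{eq:sampling}, the two terms containing one of them have $L^1(I)$
norm at most
$$
 C_It^{-1/2}\int_\Sigma^\infty\frac{t^2}{(t+\sigma)^2}\frac{d\sigma}\sigma
 =O(t^{-1/2}\log t).
$$
The term containing both has $L^1(I)$ norm at most
$C_I\int_\Sigma^\infty\sigma^{-2}d\sigma=C_I/\Sigma$. Let $t\to\infty$ and
then $\Sigma\to\infty$.
\end{proof}

\subsection{Comparison of phases}
The range of $K(t)$ is known exactly. This information determines the
product in Lemma~\ref{lem:kernel}.

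\begin{prop}\label{prop:comparison}
If $j,k$ are admissible and $x_j(t)-\tilde x_k(t)$ is bounded, then
$$
 \tau\,\Psi_j\overline{\tilde\Psi_k}\approx e^{i\theta(x_j(t)-\tilde x_k(t))}.
$$
\end{prop}
\begin{proof}
Put $\nu=\tau\Psi_j\overline{\tilde\Psi_k}$. By Lemmas~\ref{lem:local}
and~\ref{lem:kernel}, any sequence of times tending to infinity has a
subsequence along which, for almost every $\lambda$ and all $n\in\Z$,
\begin{equation}\label{eq:ae}
\begin{gathered}
 \vv_{j+n}(t)\to0,\\
 2\pi i\bigl(x_{j+n}(t)-\tilde x_k(t)\bigr)K_{j+n,k}(t)-\nu e^{in\theta}+1\to0.
\end{gathered}
\end{equation}
Fix such a $\lambda$. It suffices to show that
$\nu-e^{i\theta(x_j(t)-\tilde x_k(t))}\to0$ at this point.

The columns of $K(t)$ have norm at most one, so \eqref{eq:ae} bounds $\nu$.
Consider any further subsequence along which
$$
 \nu\to\nu_\infty,\qquad x_j(t)-\tilde x_k(t)\to\alpha,\qquad
 (K_{j+n,k}(t))_{n\in\Z}\rightharpoonup h\ \text{ in }\ell^2.
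$$
Then $2\pi i(n+\alpha)h_n=\nu_\infty e^{in\theta}-1$. For
$H=\sqrt{2\pi}\,\widehat h$, this means that
\begin{equation}\label{eq:ode}
 H'-i\alpha H=\delta_0-\nu_\infty\delta_\theta
\end{equation}
in the sense of distributions on $\R/2\pi\Z$.

By \eqref{eq:projection}, the operator $J_t=(X(t)-a)/t-L(t)$ equals
$U(X-a)U^*/t$. Its negative spectral projection is thus $U\Pi U^*$, and
$\chi(J_t)K(t)=0$ for $\chi\in C_c(0,\infty)$. Shift all indices by $j$. By
\eqref{eq:ae} and Lemma~\ref{lem:flow}, the shifted operators $J_t$
converge to $\lambda-L_0=D-\theta$ on finitely supported sequences. Hence
$\chi(D-\theta)h=0$, that is, $H=0$ on $(\theta,2\pi)$.

The jump at $0$ in \eqref{eq:ode} now gives $H(\xi)=e^{i\alpha\xi}$ on
$(0,\theta)$. The jump at $\theta$ gives $\nu_\infty=e^{i\alpha\theta}$, as
required.
\end{proof}

For any solution, define
\begin{equation}\label{eq:Phi}
 \Phi_j^\pm=\Psi_j\exp\frac{i(x_j(t)\mp\pi t)^2}{2t},
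 \qquad\text{so that}\qquad \Phi_j^+=\Phi_j^-e^{-2\pi iq_j(t)}.
\end{equation}
Let $\psi_j=\Psi_j/|\Psi_j|$, with the value $1$ where $\Psi_j=0$.

\begin{coro}\label{cor:comparison}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item One has $|\Psi_j|\approx1$ for every admissible $j$. For
$j=\lfloor\lambda t\rfloor$ and $f\in\ell^2$,
\begin{equation}\label{eq:strong}
 \sqrt t\,(Uf)_j-(\cF f)(\lambda)\psi_j\to0\qquad\text{in }L^2(I).
\end{equation}
If $f\in\Hac$ and $\cF f$ is extended by zero, this limit holds in
$L^2(\R)$.
\item Let $j,k$ be admissible, with $x_j(t)-\tilde x_k(t)$ bounded. If the
two initial states agree on a left half-line, then
$\Phi_j^+\approx\tau_+\tilde\Phi_k^+$. If they agree on a right half-line,
then $\Phi_j^-\approx\tau_-\tilde\Phi_k^-$. Here $\tau_\pm$ are unimodular
functions of $\lambda$ alone.
\end{enumerate}
\end{coro}
\begin{proof}
Take the two states to be equal, with $\tilde\cF=\cF$ and $k=j$. Then
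$\tau=1$ by \eqref{eq:lebesgue}, and Proposition~\ref{prop:comparison}
gives $|\Psi_j|\approx1$. The function
$\lambda\mapsto\Psi_{\lfloor\lambda t\rfloor}$ has squared $L^2(\R)$ norm
$\|f^\circ\|_2^2=2\pi$. By Fatou's lemma, its modulus therefore converges to
$\one_{(-\pi,\pi)}$ in $L^2(\R)$. With \eqref{eq:velocity}, this proves the
limit in $L^2(\R)$ for $f=\chi(L)f^\circ$, $\chi\in C_c(-\pi,\pi)$, and by
density for all $f\in\Hac$. For $f\perp\Hac$, \eqref{eq:strong} follows
directly from \eqref{eq:velocity}.

For two states which agree on a left half-line, part (i) and
Proposition~\ref{prop:comparison} give $|\tau|=1$. Moreover,
$$
 \frac{(x_j(t)-\pi t)^2-(\tilde x_k(t)-\pi t)^2}{2t}
 =-\theta\bigl(x_j(t)-\tilde x_k(t)\bigr)+o(1).
$$
Hence $\tau\Phi_j^+\overline{\tilde\Phi_k^+}\approx1$. The reflection
$(x_j,p_j)\mapsto(-x_{-j},-p_{-j})$ preserves \eqref{eq:CM}. Up to the
reversal of indices, it sends $L$ to $-L$, fixes $U$, and exchanges $\Phi^+$
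and $\Phi^-$. This gives the statement for right half-lines.
\end{proof}

\section{The displacement and the phase of the radiation}\label{sec:phase}
\subsection{D'Alembert's formula in the mean}
Define
$$
 d(t,\xi)=\frac{\beta_-(\xi+\pi t)-\beta_+(\xi-\pi t)}{2\pi}.
$$
This is a solution of the wave equation with speed $\pi$, and
$d(0,j)=q_j(0)-q_0(0)$. Since $\beta_\pm'\in L^2(\R)$, we have
$\beta_\pm(\xi)=o(|\xi|^{1/2})$ at infinity.

\begin{lemma}\label{lem:small}
There is an absolute constant $C$ such that, for $E\le1$ and $t\ge1$,
$$
 \frac1t\sum_{|j|\le\pi t}|q_j(t)-q_0(0)-d(t,j)|\le C\sqrt E.
$$
\end{lemma}
\begin{proof}
Let $Z_j=q_j(t)-q_0(0)-d(t,j)$. Both $\|\partial_tZ\|_2$ and
$\|Z_{\cdot+1}-Z\|_2$ are $O(\sqrt E)$, and $Z=0$ at time zero. We may
therefore assume that $\pi t$ is an integer. In this proof the frequency is
$\xi\in(-\pi,\pi)$, and we put $\Omega=\pi\xi-\xi|\xi|/2$. Then
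$$
 12\sum_{m\ge1}m^{-4}(1-\cos m\xi)=\Omega^2.
$$

Write $V'(s)=6s+V_2(s)$, so that $V_2(s)=O(s^2)$. The nonlinear part of
\eqref{eq:system} is $F_j-F_{j-1}$, where
$$
 F_j=\sum_{m\ge1}m^{-3}\sum_{0\le l<m}V_2(r_{j-l,m}),\qquad \|F\|_1\le CE.
$$
Apply Duhamel's formula to $q(t)-q(0)\in\ell^2$, and subtract the transform
of $d(t,\cdot)-d(0,\cdot)$. This gives
\begin{align*}
 \widehat Z={}&\frac{\cos t\Omega-\cos\pi t\xi}{e^{i\xi}-1}\,\widehat{r(0)}
 +\Bigl(\frac{\sin t\Omega}\Omega-\frac{i\sin\pi t\xi}{\pi(e^{i\xi}-1)}\Bigr)
 \widehat{p(0)}\\
 &+\int_0^t\frac{\sin s\Omega}\Omega(1-e^{-i\xi})\,\widehat{F(t-s)}\,ds.
\end{align*}

Fix $\chi\in C_c^\infty(-1,1)$ equal to one near zero, and split $Z$ with
the multiplier $\chi(\sqrt t\,\xi)$. By the bound on $Z_{\cdot+1}-Z$, the
high-frequency part has $\ell^2$ norm $O(\sqrt{tE})$. For
$|\xi|\le t^{-1/2}$, the two multipliers in the first line are
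$O(1+t|\xi|)=O(\sqrt t)$. By Cauchy--Schwarz, these parts contribute
$O(t\sqrt E)$ to $\sum_{|j|\le\pi t}|Z_j|$.

In the integral, the low-frequency multiplier is
$$
 \sum_\pm\pm e^{\pm i\pi s\xi}\,\chi(\sqrt t\,\xi)\,e^{\mp is\xi|\xi|/2}\,
 \frac{1-e^{-i\xi}}{2i\Omega},\qquad 0\le s\le t.
$$
Up to an integer translation, each summand is a multiplier $m(\xi)$
supported in $|\xi|\le t^{-1/2}$, with $|m|\le C$ and $|m'|\le C\sqrt t$.
Its convolution kernel has $\ell^1$ norm at most
$C\|m\|_{L^2}^{1/2}\|m\|_{H^1}^{1/2}\le C$. Hence this part of $Z$ has
$\ell^1$ norm $O(tE)$.
\end{proof}

\begin{prop}\label{prop:displacement}
For every solution in $\cE$ there is $\gamma\in L^1_{\rm loc}(-\pi,\pi)$
such that, with $j=\lfloor\lambda t\rfloor$,
$$
 q_j(t)-d(t,j)\to\gamma(\lambda)\qquad\text{in }L^1_{\rm loc}(-\pi,\pi).
$$
\end{prop}
\begin{proof}
Let $R$ be a large integer. Define a state $(x^0,p^0)$ by changing the
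initial state at the sites in $(-R,R)$ only: set the velocities to zero and
interpolate $q$ linearly between $q_{-R}$ and $q_R$. Since
$q_R-q_{-R}=o(\sqrt R)$, its energy $E_R$ tends to zero as $R\to\infty$.
Let $(x^s,p^s)$, $0\le s\le1$, be the segment in $\cE$ joining this state
to the given one.

By \eqref{eq:projection}, $x_j^s(t)$ is an eigenvalue of $X^s+tL^s$. Its
unit eigenvector $(U^s)^*\delta_j$ is continuous in $s$. Hence
$$
 \partial_sx_j^s(t)=\bigl(U^s(\partial_sX^s+t\,\partial_sL^s)(U^s)^*\bigr)_{jj}.
$$
Only finitely many rows and columns depend on $s$. Thus $\partial_sX^s$ and
$\partial_sL^s$ have rank at most $4R$ and norms bounded uniformly in $s$.
By \eqref{eq:sampling}, the right side is bounded in $L^1(I)$, uniformly in
$s$ and $t\ge1$. By \eqref{eq:strong}, it converges in $L^1(I)$ for each
$s$, since $|\psi_j|=1$. Dominated convergence shows that
$q_j(t)-q_j^0(t)$ converges in $L^1(I)$.

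For $\lambda\in I$ and large $t$, the difference $d(t,j)-d^0(t,j)$ is a
constant. Apply Lemma~\ref{lem:small} to $(x^0,p^0)$. It follows that
$q_j(t)-d(t,j)$ lies within $C\sqrt{E_R}+o(1)$ of a fixed element of
$L^1(I)$. Since $R$ is arbitrary, the Cauchy criterion applies.
\end{proof}

\subsection{The modified linear flow}
Put $\Lambda_j(t)=\exp\bigl(i\pi/4-i(j-\pi t)^2/(2t)\bigr)$.

\begin{lemma}\label{lem:linear}
Let $h\in\ell^2$, extend $\widehat h$ by zero outside $(0,2\pi)$, and let
$j=\lfloor\lambda t\rfloor$ and $\theta=\pi-\lambda$ for $\lambda\in\R$.
Then
\begin{equation}\label{eq:linear}
 \sqrt t\,(G(t)h)_j-\Lambda_j(t)e^{i\Theta(t,\theta)}\widehat h(\theta)\to0
 \qquad\text{in }L^2(\R).
\end{equation}
For an equilibrium and any admissible $j$, each of $\Phi_j^\pm$ converges
in measure to a unimodular function of $\lambda$.
\end{lemma}
\begin{proof}
Both terms in \eqref{eq:linear} have norm $\|h\|_2$, so we may take
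$\widehat h\in C_c^\infty(0,2\pi)$. Put $g=e^{i\Theta(t,\cdot)}\widehat h$.
For some $c_0>0$,
$$
 \|g'\|_{L^2}\le C\sqrt t\sum_\pm\|\beta_\pm'\|_{L^2(|\xi|>c_0t)}+o(\sqrt t)
 =o(\sqrt t).
$$
Completing the square in the Fourier integral gives
$$
 \sqrt t\,(G(t)h)_j=\Lambda_j(t)\,\bigl(e^{i\partial^2/(2t)}g\bigr)(\pi-j/t).
$$
By Plancherel's theorem,
$\|e^{i\partial^2/(2t)}g-g\|_{L^2}\le Ct^{-1/2}\|g'\|_{L^2}$. Replacing
$\pi-j/t$ by $\theta$ costs at most $Ct^{-1}\|g'\|_{L^2}$ in $L^2$. This
proves \eqref{eq:linear}.

For an equilibrium $x_j=j+q_0$, we have $U=e^{-it\omega(D)}$ and
$\Theta=0$. We may take $(\cF h)(\lambda)=\widehat h(\theta)$, since by
Lemma~\ref{lem:local} another choice multiplies $\Psi_j$ asymptotically by
a unimodular function of $\lambda$. For $\widehat h\in C_c^\infty(0,2\pi)$,
we have $e^{i\partial^2/(2t)}\widehat h\to\widehat h$ uniformly. The
preceding identity and Lemma~\ref{lem:local} then give
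$\Psi_j\approx\Lambda_j(t)$. Hence
$\Phi_j^\pm\approx e^{i\pi/4+i(\lambda\mp\pi)q_0}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:resolution}: soliton resolution in the energy space}
\begin{proof}
Let $j=\lfloor\lambda t\rfloor$. We first show that
\begin{equation}\label{eq:Y}
 Y_t(\lambda)=\Phi_j^+\,e^{-i\beta_+(-\theta t)}
\end{equation}
converges in $L^1(I)$ for every $I$.

For a large integer $R$, let $(\tilde x,\tilde p)$ agree with the initial
state at the sites $n\le-R$, and put $\tilde q_n=q_{-R}$ and $\tilde p_n=0$
for $n>-R$. Its energy $\tilde E_R$ tends to zero as $R\to\infty$. It agrees
with the given state on a left half-line and with an equilibrium on a right
half-line. Let $k$ be the first index with $\tilde x_k(t)\ge x_j(t)$. Apply
Corollary~\ref{cor:comparison}(ii) to both pairs of states, and use
\eqref{eq:Phi} and Lemma~\ref{lem:linear}. We obtain
\begin{equation}\label{eq:chain}
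 \Phi_j^+\approx\tau_+\tilde\Phi_k^+
 =\tau_+\tilde\Phi_k^-e^{-2\pi i\tilde q_k(t)}
 \approx\tau_R(\lambda)\,e^{-2\pi i\tilde q_k(t)},
\end{equation}
with $|\tau_R|=1$. All terms are bounded in $L^2(I)$, so the errors tend to
zero in $L^1(I)$.

For $\lambda\in I$ and large $t$, the quantity
$2\pi\tilde d(t,k)+\beta_+(k-\pi t)$ is constant. Since
$|k-\lambda t|\le C_R\sqrt t$, Cauchy--Schwarz and Fubini give
$$
 \int_I|\beta_+(k-\pi t)-\beta_+(-\theta t)|^2\,d\lambda
 \le C_R\int_{\xi<-c_It}|\beta_+'(\xi)|^2\,d\xi\to0.
$$
Each value of $k$ is taken on a set of measure at most $C/t$. Here $C$
depends only on the bounds for the particle spacings, and so not on $R$.
Lemma~\ref{lem:small} therefore gives a constant $\alpha_R$ with
$$
 \limsup_{t\to\infty}
 \|2\pi\tilde q_k(t)+\beta_+(-\theta t)-\alpha_R\|_{L^1(I)}
 \le C\tilde E_R^{1/2}.
$$
By \eqref{eq:chain},
$\limsup_{t}\|Y_t-\tau_Re^{-i\alpha_R}\|_{L^1(I)}\le C\tilde E_R^{1/2}$.
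Since $R$ is arbitrary, $Y_t$ converges in $L^1(I)$ to a unimodular
function $Y$.

By Proposition~\ref{prop:displacement},
$q_j(t)\approx d(t,\lambda t)+\gamma$. As $d(t,\lambda t)=o(\sqrt t)$, this
gives $q_j(t)^2/t\approx0$. Consequently
$$
 -\frac{(x_j(t)-\pi t)^2}{2t}\approx-\frac{(j-\pi t)^2}{2t}
 +\theta\,d(t,\lambda t)+\theta\gamma.
$$
The definitions give
$\beta_+(-\theta t)+\theta\,d(t,\lambda t)=\Theta(t,\theta)$. Hence, by
\eqref{eq:Phi} and \eqref{eq:Y},
$$
 \psi_j\approx\Psi_j\approx
 Ye^{i\theta\gamma-i\pi/4}\,\Lambda_j(t)\,e^{i\Theta(t,\theta)}.
$$
Define $h_+$ by
$$
 \widehat h_+(\theta)=Y(\lambda)\,e^{i\theta\gamma(\lambda)-i\pi/4}\,
 (\cF\wac)(\lambda).
$$
Then $|\widehat h_+(\pi-\lambda)|^2=\varrho(\lambda)$.
Corollary~\ref{cor:comparison}(i), \eqref{eq:linear} and dominated
convergence give $\|U\wac-G(t)h_+\|_2\to0$.
Proposition~\ref{prop:solitons} now proves
\eqref{eq:resolution}--\eqref{eq:positions} for $t\to+\infty$.

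For negative times, apply this result to the solution $(x(-t),-p(-t))$. Its
initial Lax matrix is $-\overline L$, and its vector $w$ is $-\overline w$.
It therefore has speeds $-c_n$ and density $\varrho(-\lambda)$, and
conjugating \eqref{eq:center} shows that it has the same $b_n$. Its
functions $\beta_\pm$ are $-\beta_\mp$, so its phase correction at
$(t,2\pi-\theta)$ is $-\Theta(-t,\theta)$. The reversal replaces $\cW\vv$
by $-\overline{\cW\vv}$, and complex conjugation exchanges the frequencies
$\theta$ and $2\pi-\theta$. This gives the statements for $t\to-\infty$.

Finally, if $r(0),p(0)\in\ell^1$, then $\beta_\pm$ have limits at both ends
of $\R$. Thus $e^{i\Theta(t,D)}$ converges strongly to a unitary multiplier
in each time direction, and this multiplier can be absorbed into $h_\pm$.
\end{proof}

\section{Uniqueness and stability of solitary waves}\label{sec:stability}
By \eqref{eq:sumrule} and Proposition~\ref{prop:one}, the solitary waves of
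speed $c$ minimize the energy among the states whose Lax matrix has the
eigenvalue $c$. We need the compactness of minimizing sequences.

\begin{lemma}\label{lem:compact}
Let $|c|>\pi$. Suppose that states $(x^l,p^l)\in\cE$ have Lax eigenvalues
$c^l\to c$ and energies $E^l\to(c^2-\pi^2)/2$. Then
$\inf_y\|\vv^l-\Sol_c(\cdot-y)\|_2\to0$.
\end{lemma}
\begin{proof}
It suffices to argue along a subsequence. Let $\varphi^l$ be corresponding
unit eigenvectors. By \eqref{eq:basic},
$$
 |c^l|-\pi\le\|(L^l-L_0)\varphi^l\|_2\lesssim\|\varphi^l\|_\infty^{1/2}.
$$
After shifting indices and translating positions, we may assume that
$x_0^l=0$, that the states converge locally to some $(x,p)$, and that
$\varphi^l\rightharpoonup\varphi\ne0$. Since $L^l\to L$ strongly,
$L\varphi=c\varphi$. By \eqref{eq:sumrule} and Fatou's lemma,
$$
 c^2-\pi^2\le2E\le\lim_l2E^l=c^2-\pi^2.
$$
Hence $\mu$ is a point mass at $c$, and $\vv=\Sol_c(\cdot-y)$ by
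Proposition~\ref{prop:one}. The nonnegative summands of $E^l$ converge, and
so do their sums. They therefore converge in $\ell^1$. This makes the tails
of $\vv^l$ uniformly small in $\ell^2$, so $\vv^l\to\vv$ in $\ell^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stability}: uniqueness and stability}
\begin{proof}
Under the hypothesis of (i), the shifted vectors $w_{\cdot+j(t)}(t)$ are
precompact in $\ell^2$, by Lemma~\ref{lem:flow}. The measures
$\sum_j|w_j(t)|^2\delta_{j/t}$ thus concentrate at the points $j(t)/t$. By
\eqref{eq:velocity}, $\mu$ is zero or a point mass. In the first case
$E=0$. In the second, Theorem~\ref{thm:spectrum}(ii) places the atom
outside $[-\pi,\pi]$. Proposition~\ref{prop:one} and uniqueness of the flow
then give \eqref{eq:wave}.

For (ii), $L$ and $E$ depend continuously on $\vv$, and shifting indices
reduces the center $y$ to the compact interval $[0,1]$. Hence the initial
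Lax matrix has an eigenvalue $c'$ such that $|c'-c|$ and
$2E-(c'^2-\pi^2)$ tend to zero with $\eps_0$. Both quantities are conserved.
If orbital stability failed, the states at the offending times would
contradict Lemma~\ref{lem:compact}.

For small $\eps_0$, \eqref{eq:sumrule} shows that every other speed
satisfies $|c_n|<\pi+\eps/2$. Each of the corresponding waves tends to zero
in $\ell^2$ on $|j|\ge(\pi+\eps)|t|$. The radiation is
$$
 \cW^{-1}G(t)h_\pm=\bigl(\Ima G(t)\cA^{-1}h_\pm,\ \Rea G(t)h_\pm\bigr).
$$
It also tends to zero there, by \eqref{eq:linear} and time reversal. The
last assertion now follows from \eqref{eq:resolution}.
\end{proof}

\end{document}
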